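\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convnot}{Convention and notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Ga}{\mathbb{G}_{\mathrm a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
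\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Tl}{T^*_{\log}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Perverse sheaves, curves and variations of Hodge structure]{Perverse sheaves come from curves\\ and variations of Hodge structure}
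\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{perverse sheaf, holonomic $\mathcal D$-module, variation of Hodge structure, logarithmic connection, Mellin transform}
\subjclass[2020]{14F10, 14D07, 14D20, 32S60}

\begin{abstract}
We prove that every simple perverse sheaf on a complex algebraic variety is a constituent of a direct image $Rf_*(H\otimes g_1^{-1}L_1\otimes\dots\otimes g_n^{-1}L_n)$, where $H$ underlies a polarizable complex variation of Hodge structure and the $L_i$ are local systems on curves. There is no condition on the rank or on the local monodromy. In a holomorphic family of regular holonomic $\mathcal D$-modules on a projective manifold, only the $L_i$ have to move: locally in the parameter, the other data range over a finite set.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The relative Riemann--Hilbert correspondence of Fiorot, Monteiro Fernandes and Sabbah \cite{FMFS1,FMFS2} identifies holomorphic families of regular holonomic $\cD$-modules with holomorphic families of constructible complexes. It does not say where such families come from. On a curve they are abundant, since the fundamental group of an affine curve is free. In higher dimension the familiar examples, such as the modules generated by $f_1^{s_1}\cdots f_p^{s_p}$ or the flat line bundles on an abelian variety, are obtained from curves by geometric operations. At the other extreme, rigid local systems on projective manifolds underlie variations of Hodge structure \cite{Sim92}. We show that these two sources account for everything.

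This was known in rank two. By a theorem of Corlette and Simpson \cite{CS}, a local system with Zariski dense monodromy in $\mathrm{SL}_2(\C)$, quasi-unipotent at infinity, is either projectively the pullback of a local system on an orbifold curve, or is rigid and underlies a variation of Hodge structure. In higher rank pullbacks do not suffice: Simpson \cite{Sim93} obtained new families by taking higher direct images. The problem of describing all local systems by such constructions is discussed in \cite{Sim04}.

\begin{convnot}
Varieties are quasi-projective over $\C$. Sheaves are taken in the classical topology and constructibility is algebraic. A \emph{constituent} of a constructible complex is a simple subquotient of one of its perverse cohomology sheaves. An irreducible local system $L$ \emph{occurs} in a complex if $\IC(L)$ is a constituent. A local system is \emph{Hodge} if it underlies a polarizable complex variation of Hodge structure. For $\omega\in(\C^*)^m$, we let $\chi_\omega$ be the rank one local system on $\Gm^m$ with monodromy~$\omega$.

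Throughout, $U=X\smallsetminus D$, where $X$ is smooth, projective and connected of dimension $d\geq1$, and $D=D_1\cup\dots\cup D_\ell$ is a simple normal crossing divisor which is the support of an effective ample divisor. We assume that $U$ has an \'etale map to $\mathbb{A}^d$. Every irreducible variety of positive dimension contains such a dense open set. We let $C\subset U$ be a general complete intersection curve, so that its closure is transverse to $D$ and $\pi_1(C)\to\pi_1(U)$ is onto.
\end{convnot}

Fix $r\geq1$, and put $m=\ell r$ and $N=r^2b_1(C)+r$. A \emph{marking} of a local system $L$ of rank $r$ on $U$ is a point $\omega=(\omega_{ij})\in(\C^*)^m$ such that $\omega_{i1},\dots,\omega_{ir}$ are the eigenvalues of the monodromy around $D_i$. We set
\[
F_{L,\omega}=(L^\vee|_C)^{\boxtimes N}\boxtimes\chi_\omega ,
\]
an external product of local systems on the curves that make up $C^N\times\Gm^m$. Our main result reconstructs $L$ from $F_{L,\omega}$.

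\begin{theo}\label{T:main}
There exist a dense Zariski open subset $U^\circ\subset U$, finitely many diagrams of smooth varieties
\[
U\xleftarrow{\ f_a\ }Y_a\xrightarrow{\ g_a\ }C^N\times\Gm^m,
\]
and Hodge local systems $H_a$ on $Y_a$, with the following property. For every irreducible local system $L$ of rank $r$ on $U$ and every marking $\omega$, there is, for some $a$ and $i$, an embedding
\[
L|_{U^\circ}\hookrightarrow R^if_{a*}\bigl(H_a\otimes g_a^{-1}F_{L,\omega}\bigr)|_{U^\circ}.
\]
\end{theo}

The data $(Y_a,f_a,g_a,H_a)$ do not depend on $L$, so all the moduli of $L$ are carried by the curves. In rank one the theorem follows from Jacobi inversion, which writes a point of the Albanese variety as a sum of points of $C$. We do not prove that the $H_a$ can be taken of geometric origin, nor do we treat irregular singularities.

The kernel of the transform is first obtained by integrating the universal connection over its moduli space. Let $Z_s$ be the moduli space of framed semistable logarithmic connections on $(X,D)$ with a given Hilbert polynomial and given exponents $s\in\C^m$ (see Section~\ref{ss:moduli}), and let $\cE$ be the universal sheaf. Although $Z_s$ is not proper, we have the following finiteness property.

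\begin{theo}\label{T:hol}
For every $n$, the direct image $K^n_s=R\pr_{U^n*}(\cE^{\boxtimes n})$ of the algebraic coherent sheaf $\cE^{\boxtimes n}$ on $U^n\times Z_s$ is a bounded complex of $\cD_{U^n}$-modules with holonomic cohomology.
\end{theo}

In rank one this belongs to the Fourier--Mukai transformation of Laumon and Rothstein \cite{Lau,Rot}. For certain connections of rank two on $\PP^1$, complexes of this kind were computed by Arinkin \cite{Ari01} and by Arinkin and Fedorov \cite{AF}. Kernels attached to all local systems on a variety of higher dimension appear in conjectures of Kontsevich \cite{Kon}.

The singularities along $D$ create a second difficulty: the kernel $K_s^n$ depends on $s$, and the exponents vary in families. Hecke transformations show that this dependence is periodic, and we remove it by an inverse Mellin transform. Let $k_0\subset\C$ be a countable algebraically closed field, $Y$ a smooth variety over $k_0$, and $k=k_0(\sigma_1,\dots,\sigma_\mu)$. Following the terminology of \cite{EtV}, call a $\cD_{Y_k}$-module $M$ \emph{periodic} if it carries an action of $\Z^\mu$ which is semilinear with respect to the translations of $\sigma$. A point $\sigma\in\C^\mu$ which is generic over $k_0$ gives a module $M_\sigma$ on $Y_\C$. We say that a property holds for \emph{almost all} $\sigma$ if, for almost all $(\sigma_2,\dots,\sigma_\mu)$, it holds for all $\sigma_1$ outside a countable set. Such $\sigma$ are dense in $\C^\mu$.

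\begin{theo}\label{T:mellin}
Let $Y$ be affine and let $M$ be a periodic holonomic $\cD_{Y_k}$-module. There is a constructible complex $P$ on $Y_\C\times\Gm^\mu$ such that, for almost all $\sigma$, every constituent of $\Sol(M_\sigma)$ is a constituent of $R\pr_{Y!}(P\otimes\chi_{\exp 2\pi i\sigma})$.
\end{theo}

No regularity is assumed here, and we shall not need to know that $K^n_s$ is regular.

The proof of Theorem~\ref{T:hol}, in Section~\ref{S:hol}, degenerates connections to Higgs sheaves. An analogue of Abel's theorem on the spectral varieties shows that a certain support is isotropic, and this gives a growth estimate to which Bernstein's criterion applies. Theorem~\ref{T:mellin} is proved in Section~\ref{S:mellin} by filtering the solutions of a difference equation by their growth. In Section~\ref{S:main} we deduce that finitely many constructible kernels reconstruct all $L$. Scaling the Higgs field permutes the local systems $L$, so it turns such a system of kernels into another one. In the limit the kernels become Hodge.

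Theorem~\ref{T:main} applies to each stratum of a constructible complex, and gives the statements announced in the abstract.

\begin{coro}\label{C:perv}\mbox{}
\begin{enumerate}
\item Every simple perverse sheaf on a variety $V$ is a constituent of a complex
\[
Rf_*(H\otimes g_1^{-1}L_1\otimes\dots\otimes g_n^{-1}L_n),
\]
where $f:Y\to V$ is a morphism from a smooth variety, $H$ is a Hodge local system on $Y$, the $g_i:Y\to C_i$ are morphisms to smooth curves, and $L_i$ is a local system on $C_i$.
\item Let $V$ be smooth and projective, $S$ a complex manifold, $S'\subset S$ a compact set, and $\cM\in\mathsf{D}^{\mathrm b}_{\mathrm{rhol}}(\cD_{V\times S/S})$. Then finitely many systems $(Y,f,H,(g_i))$ suffice for all the constituents of all the complexes $\Sol(Li_s^*\cM)$, $s\in S'$.
\end{enumerate}
\end{coro}

\section{Review on harmonic bundles and integral transforms}\label{S:review}

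We recall the results of non-abelian Hodge theory that we need, and add two lemmas on constituents of direct images. For algebraic $\cD$-modules we refer to \cite{HTT}.

\subsection{Scaling the Higgs field}
A semisimple local system $W$ on a smooth variety $Y$ has a tame, pure imaginary harmonic metric. It therefore defines a polystable parabolic Higgs bundle $(E_*,\theta)$ on a normal crossing compactification $(\overline Y,\partial Y)$. For $t\in\R_{>0}$, the bundle $(E_*,t\theta)$ comes in the same way from a semisimple local system, denoted by $tW$.

\begin{theorem}[Simpson, Mochizuki]\label{T:NAH}\mbox{}
\begin{enumerate}
\item\label{NAH1} Tensor product, duality and pullback preserve semisimple local systems and commute with the action of $\R_{>0}$. This action preserves irreducibility, and changes an eigenvalue $\omega$ of a local monodromy into $\omega|\omega|^{t-1}$. Its fixed points are the Hodge local systems.
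\item\label{NAH2} In suitable bases, the monodromy representations of the $tW$, $0<t\leq1$, form a relatively compact set. Every irreducible limit point for $t\to0$ is Hodge.
\item\label{NAH3} The direct image of a semisimple perverse sheaf by a projective morphism is a direct sum of shifted simple perverse sheaves.
\end{enumerate}
\end{theorem}

For \eqref{NAH1} see \cite{Sim90}, \cite[Th.\,9.4 and Ch.\,10]{Moc06} and \cite[Ch.\,25]{Moc07}, as well as \cite[Prop.\,2.9]{DY} and \cite[Lem.\,7.19]{BBT}. For \eqref{NAH2} see \cite[\S10.1.3]{Moc06}, and for \eqref{NAH3} see \cite{Moc07}.

\begin{proposition}\label{P:betti}
Let $W$ be semisimple on $Y$, and let $Y'\subset Y$ be smooth and closed. The dimension of $H^*(Y,tW)$ and the rank of $H^*(Y,tW)\to H^*(Y',tW)$ do not depend on $t$.
\end{proposition}

\begin{proof}
We use the following facts from \cite[\S5.3, \S7.2, \S10.3]{Moc15}. The harmonic bundle attached to $W$, localized along $\partial Y$, underlies a mixed twistor $\cD$-module on $\overline Y$. Near $\lambda=\lambda_0$ this module is induced, from logarithmic differential operators, by the step of index $(1,\dots,1)$ of the parabolic filtration at $\lambda_0$. It has no $\cO_{\C_\lambda}$-torsion, and the cohomology sheaves of its direct image to a point are locally free on $\C_\lambda$.

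The de Rham complexes of its fibres at $\lambda=0$ and $\lambda=1$ thus have the same Betti numbers. At $\lambda=1$ the exponents of the inducing lattice have real part in $[-1,0)$, since the metric is pure imaginary. The fibre is therefore the meromorphic extension, which computes $H^*(Y,W)$. At $\lambda=0$ the fibre is $\Sym T_{\overline Y}\otimes_{\Sym T_{\overline Y}(-\log\partial Y)}E_{(1,\dots,1)}$, whose Higgs complex does not change, up to isomorphism, when $\theta$ is multiplied by $t$. This proves the first assertion.

Let $\widetilde Y$ be the deformation of $Y$ to the normal bundle of $Y'$. It is the union of $Y\times\Gm$ and of this bundle, and it maps to $Y$. Write $b(\cdot)$ for the total Betti number with coefficients in the pullback of $tW$. By the Gysin sequence, twice the rank in question equals $2b(Y)+b(Y')-b(\widetilde Y)$.
\end{proof}

\subsection{Constituents in families}

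\begin{lemma}\label{L:closed}
Let $f:Y\to U$ be a morphism, with $Y$ smooth and connected. The set of pairs
\[
(W,L)\in\Hom(\pi_1(Y),\mathrm{GL}_\rho)\times\Hom^{\mathrm{irr}}(\pi_1(U),\mathrm{GL}_r)
\]
such that $L$ occurs in $Rf_*W$ is Zariski closed.
\end{lemma}

\begin{proof}
We may shrink $U$ so that $f$ is a topological fibration. For a family $W$ over a Noetherian ring, the representations $M^i=R^if_*W$ of $\pi_1(U)$ are the cohomology of a perfect complex compatible with base change. By generic freeness the set is constructible.

Now let the ring be a discrete valuation ring with maximal ideal $\mathfrak m$, and suppose that $L$ is a subquotient of $M^i$ over the field of fractions. Then some lattice in $L$ is a quotient of two saturated submodules of $M^i/\text{torsion}$. Its reduction is $L/\mathfrak mL$, because the latter is irreducible. So $L/\mathfrak mL$ is a subquotient of $M^i/\mathfrak mM^i\subset R^if_*(W/\mathfrak mW)$, and the set is stable under specialization.
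\end{proof}

\begin{definition}
Let $(F_\iota)$ be any collection of local systems on a variety $V$. A collection $(A_\iota)$ of constructible complexes on $Y$ is \emph{dominated} by $(F_\iota)$ if there is a single constructible complex $P$ on $Y\times V$ such that, for each $\iota$, every constituent of $A_\iota$ is a constituent of $\Phi_P(F_\iota):=R\pr_{Y!}(P\otimes F_\iota)$.
\end{definition}

Taking direct sums of the complexes $P$, one sees that domination is preserved by extensions. To treat direct images we use an exact functor, as in \cite{Bei}. Let $\Gamma$ be a smooth projective curve, and fix a Whitney stratification of $Y\times\Gamma$. Choose $u\neq u'$ in $\Gamma$ such that $Y\times\{u\}$ and $Y\times\{u'\}$ are transverse to the strata. Let $\cB$ be the constant sheaf on $\Gamma\smallsetminus\{u,u'\}$, extended by zero at $u$ and by the derived direct image at $u'$. If $A$ is perverse for this stratification, so is $A\otimes\cB$. By transversality, it is both the $!$-extension of its restriction to $Y\times(\Gamma\smallsetminus\{u\})$ and the $*$-extension of its restriction to $Y\times(\Gamma\smallsetminus\{u'\})$. These two sets are affine over $Y$. By Artin's vanishing theorem,
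\begin{equation}\label{E:exact}
A\longmapsto R\pr_{Y*}(A\otimes\cB)
\end{equation}
is exact for the perverse $t$-structures.

\begin{lemma}\label{L:dom}
Let $\Gamma^\circ$ be a smooth curve. If $(A_\iota)$ on $Y\times\Gamma^\circ$ is dominated by $(F_\iota)$, and if the $F'_\iota$ are local systems on $\Gamma^\circ$, then $(R\pr_{Y!}(A_\iota\otimes F'_\iota))$ is dominated by $(F_\iota\boxtimes F'_\iota)$.
\end{lemma}

\begin{proof}
Let $j:Y\times\Gamma^\circ\to Y\times\Gamma$ be the compactification. Each constituent $A$ of $j_!(A_\iota\otimes F'_\iota)$ is one of $A'_\iota=j_!(\Phi_P(F_\iota)\otimes F'_\iota)$. The $A'_\iota$ are constructible for a stratification independent of $\iota$; choose $u,u'\in\Gamma^\circ$ accordingly. The constituents of $R\pr_{Y*}A$ are among those of the images of $A$ by three functors: \eqref{E:exact}, and the restrictions to $u$ and to $u'$. These functors are exact up to a shift, so we may replace $A$ by $A'_\iota$. By proper base change, each of them sends $A'_\iota$ to a complex $\Phi_{P'}(F_\iota\boxtimes F'_\iota)$ with $P'$ independent of $\iota$.
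\end{proof}

\section{The tautological complex on the de Rham moduli space}\label{S:hol}

\subsection{Framed logarithmic $\lambda$-connections}\label{ss:moduli}
Fix $x_0\in U$, a Hilbert polynomial $Q$ of rank $r$, and $s=(s_{ij})\in\C^m$. We consider torsion-free coherent sheaves $E$ on $X$ with Hilbert polynomial $Q$, endowed with an integrable $\lambda$-connection $\nabla:E\to\Omega^1_X(\log D)\otimes E$ having \emph{exponents} $s$, that is,
\[
\textstyle\prod_j(\Res_{D_i}\nabla-\lambda s_{ij})=0\quad\text{on }E|_{D_i},\qquad i=1,\dots,\ell.
\]
Semistability is taken in the sense of Gieseker. A \emph{framing} of a semistable $E$ is a linear form $\phi$ on $E\otimes\C(x_0)$ which kills no nonzero $\nabla$-stable subsheaf with the same reduced Hilbert polynomial. The group $\Gm$ acts by scaling $\lambda$ and $\nabla$. For $\lambda=0$ we write $\theta$ instead of $\nabla$, and we have the Hitchin map
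\[
h=(\tr\theta^j/j)_{1\leq j\leq r},\quad\text{with values in}\quad B=\textstyle\bigoplus_jH^0(X,\Sym^j\Omega^1_X(\log D)).
\]

\begin{lemma}\label{L:moduli}
Framed semistable objects have a fine quasi-projective moduli scheme $\lambda:Z'\to\mathbb A^1$, with a $\Gm$-linearized ample line bundle. Every point has a limit when the element of $\Gm$ tends to $0$. On the fibre $Z'_0$ over $\lambda=0$, the map $h$ is projective.
\end{lemma}

\begin{proof}
Apply \cite[I, \S\S3--4]{Sim94} to the Rees algebra of logarithmic differential operators; the condition on the residues is closed. Semistable objects with a basis of $H^0(E(l))$, for a fixed large $l$, form a scheme with an action of a general linear group and a good quotient $\mathsf M$. Adding a linear form $\phi$ gives a scheme which is still affine over $\mathsf M$. Let $Z'$ be its geometric invariant theory quotient over $\mathsf M$ for the character $\det^{\pm1}$.

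A one-parameter subgroup has a limit at $(E,\phi)$ exactly when it defines a filtration of $E$ by subobjects with the same reduced Hilbert polynomial, whose part of positive weight is killed by $\phi$. By the criterion of \cite{King}, for the appropriate sign, the semistable points are those where $\phi$ is a framing. They have trivial stabilizers: if an automorphism $g$ preserves $\phi$, then $\phi$ kills the image of $g-1$. Hence $Z'$ is a fine moduli space, projective over $\mathsf M$. Its polarization is a combination of determinants of cohomology, so it is linearized.

It is enough to check the last two assertions on $\mathsf M$. They follow from Langton's theorem \cite[\S5.1]{Lan}, applied to the family $(E,t\nabla)$, and from \cite[II, Th.\,6.11]{Sim94}, whose proof applies to Higgs fields with values in any vector bundle.
\end{proof}

The space $Z_s$ of Theorem~\ref{T:hol} is the fibre of $Z'$ over $\lambda=1$. We normalize weights so that $\lambda$ has weight one. The next argument is that of \cite{Tel}.

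\begin{lemma}\label{L:weights}
For every equivariant coherent sheaf $\cF$ on $X^n\times Z'$, the weights of $H^*(X^n\times Z',\cF)$ are bounded below.
\end{lemma}

\begin{proof}
Embed $X^n\times Z'$ as a closed subscheme of an invariant open subset $\Omega$ of a projective space with a linear action. Stratify $\Omega$ by the attracting sets of the fixed components of the projective space. The local cohomology of $\cF$ along a stratum is filtered by shifts of $Li^*\cF\otimes\det\nu\otimes\Sym^j\nu$, $j\geq0$, where the normal bundle $\nu$ has positive weights. Since limits exist in $Z'$, the support of $Li^*\cF$ lies in the vector bundle formed by the points of the stratum whose limit is in $\Omega$. The fibre coordinates of this bundle also have positive weights, and the bound follows.
\end{proof}

\subsection{A support in the cotangent bundle}\label{ss:support}
Let $Z\subset Z'$ be the subscheme defined by the $\lambda$-torsion of $\cO_{Z'}$. It is flat over $\mathbb A^1$, with fibres $Z_s$ over $1$ and $Z_0\subset Z'_0$ over $0$. Locally on $Z$, the map $h:Z_0\to B$ has lifts $\tilde h:Z\to B$. Two lifts differ by $\lambda u$, for a unique map $u$ to $B$. We let $\cP$ be the holomorphic line bundle on $Z_0^\an\times B^*$ with transition functions $\exp(-\langle p,u\rangle)$, where $p\in B^*$. Its restriction to $Z_0^\an\times\{p\}$ is denoted by $\cP_p$.

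Let $\pi:\Tl\to X$ be the logarithmic cotangent bundle. The sheaf $\cV=\cE^{\boxtimes n}$ on $X^n\times Z$ is flat over $Z$. Its restriction $\cV_0$ to $X^n\times Z_0$ is the direct image of a coherent sheaf $\cG$ on $(\Tl)^n\times Z_0$. By Grauert's theorem,
\[
\cN=Rh_*(\cG^\an\otimes\cP)
\]
is a bounded complex with coherent cohomology on $(\Tl)^n\times B\times B^*$. Let $\Sigma$ be its support and let $e=\dim B$.

\begin{proposition}\label{P:dim}
We have $\dim\Sigma\leq nd+e$.
\end{proposition}

The proof occupies the next two subsections. The use of a Picard group to restrict the support of a direct image follows Arinkin \cite{Ari11}. The isotropy of the resulting locus is an analogue of Mumford's theorem on zero-cycles \cite{Mum}.

\subsection{An Abel relation on the spectral variety}\label{ss:abel}
For $b\in h(Z_0)$, let $X_b\subset\Tl$ be the reduced zero locus of the corresponding characteristic polynomial. It is finite over $X$, and it is the support of every Higgs sheaf in $h^{-1}(b)$. Fix $(z_1,\dots,z_n,b,p)\in\Sigma$, so that $z_i\in X_b$, and put
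\[
A=\{z_1,\dots,z_n\}\cup(X_b\cap\pi^{-1}(x_0)),\qquad \HH=H^1(X_b,A;\Z)\otimes\C^*.
\]
The torus $\HH$ parametrizes rank one local systems on $X_b$ trivialized along $A$. Let $Z^{(k)}$ be the $k$-th infinitesimal neighbourhood in $Z'$ of the fibre of $h:Z'_0\to B$ over $b$, and let $Z_0^{(k)}=Z_0\cap Z^{(k)}$. We restrict $\cG$ to the product of the $k$-th neighbourhood of $(z_1,\dots,z_n)$ with $Z_0^{(k)}$, and regard the result as a coherent sheaf $\cG_k$ on $Z_0^{(k)}$.

\begin{lemma}\label{L:twist}
The torus $\HH$ acts holomorphically on the $Z^{(k)}$, compatibly with $k$, and preserves $\lambda$ and $h$. For $\lambda=0$ it acts by tensoring the sheaves on $\Tl$. It preserves $Z_0^{(k)}$, and the action lifts to $\cG_k$ and to $\cP_p$.
\end{lemma}

\begin{proof}
Let $x\in X$. Consider the ring of operators by which the stalk at $x$ of the analytic Rees algebra acts on $\cE$ along $\{x\}\times Z^{(k)}$. In this ring $\lambda$ is nilpotent and divides all commutators, and the quotient by a nilpotent ideal is a quotient of $(\pi_*\cO_{X_b})_x$. The idempotents of $(\pi_*\C_{X_b})_x$ therefore lift. A lift $\epsilon$ is central, because $\operatorname{ad}\epsilon$ is nilpotent and equal to its cube; hence it is unique. Thus $\pi_*\C_{X_b}$ acts on $\cE$ by horizontal $\cO$-linear endomorphisms.

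For $\xi\in\HH$ we form $\cE\otimes_{\pi_*\C_{X_b}}\pi_*\xi$. This family depends holomorphically on $\xi$, is isomorphic to $\cE$ locally on $X$, and inherits a linear form at $x_0$. Since $\HH$ is connected, the operation preserves the Hilbert polynomials of all subobjects at closed points. It therefore preserves semistability and the framing condition. The analytic universal property of the moduli space \cite[I, \S5]{Sim94} gives the action on $Z^{(k)}$.

The induced automorphisms of the formal completion of $Z'$ preserve the $\lambda$-torsion and permute the local lifts of $h$. So they preserve $Z_0^{(k)}$ and act on $\cP_p$. The trivializations at the $z_i$ give the action on $\cG_k$.
\end{proof}

Let $\cO^c$ be the sheaf of continuous functions on $X_b$ which are holomorphic on the smooth locus. It is the structure sheaf of the seminormalization $X_b^{\mathrm{sn}}$. We think of $a\in\Gamma(X_b,\cO^c/\C)$ as a closed one-form; it can be integrated over $H_1(X_b,A;\Z)$. On the inverse images of small open sets $V\subset X$, choose primitives $g_V$ of $a$ which vanish on $A$. The cocycle $\exp t(g_V-g_{V'})$ defines a one-parameter subgroup $c_a:\C\to\HH$.

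Near a general point of $X$, the variety $X_b$ is the union of the graphs of the eigenforms $\xi_1,\dots,\xi_r$ of $\theta$, counted with multiplicity. On these sheets $a$ induces one-forms $a_1,\dots,a_r$. We set
\[
\Tr a=\bigl(\textstyle\sum_i\xi_i^{j-1}a_i\bigr)_{1\leq j\leq r}.
\]

\begin{lemma}\label{L:unip}
Through $c_a$, the additive group acts algebraically on $Z_0^{(k)}$ and on $\cG_k$.
\end{lemma}

\begin{proof}
Let $W\subset\Tl$ be the smallest thickening of $X_b$ on which the universal Higgs sheaf over $Z'_0\cap Z^{(k)}$ is defined. The sheaf $\cO_W$ has no $\cO_X$-torsion. Hence $\Gamma(W,\cO)\to\Gamma(A',\cO)$ is injective for a large enough thickening $A'\subset W$ of $A$. We also require $A'$ to contain the fibre of $W$ over $x_0$ and the $k$-th neighbourhoods of the $z_i$. Line bundles on $W$ trivialized along $A'$ form a group scheme $\Pic(W,A')$, with a universal bundle \cite[Ch.\,8]{BLR}. Its identity component acts algebraically on $Z'_0\cap Z^{(k)}$ and on the tautological sheaf along the neighbourhoods of the $z_i$, and $\HH$ acts through it.

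The functions $\exp(tg_V)$ show that $c_a$ takes values in the kernel of $\Pic(W,A')\to\Pic(X_b^{\mathrm{sn}},A)$. An element of order $l$ of this kernel defines a $\mu_l$-torsor on $W$, trivialized along $A$, which becomes trivial on $(X_b^{\mathrm{sn}},A)$. As $X_b^{\mathrm{sn}}\to W$ is a homeomorphism, this element is zero. The kernel is therefore torsion-free, so its identity component is a vector group, and the image of $c_a$ in it is algebraically parametrized.
\end{proof}

\begin{lemma}\label{L:fixed}
The element $\Tr a$ belongs to $B$. At every fixed point $\zeta\in Z_0^{(k)}$ of $c_a$, the element $c_a(t)$ acts on the fibre of $\cP_p$ by $\exp(\pm t\langle p,\Tr a\rangle)$, with a sign that depends only on conventions.
\end{lemma}

\begin{proof}
Fixed points exist by Lemma~\ref{L:unip} and Borel's theorem. Let $w$ be the vector field generating the action on the formal completion of $Z$. Over each $V$ it lifts to an $\cO_X$-linear derivation $w_V$ of $\cE$ which commutes with $\nabla$, and $w_V-w_{V'}=\varepsilon(g_V-g_{V'})$ with a universal sign $\varepsilon$. Since $w$ vanishes at $\zeta=(E,\theta,\phi)$, the derivation $w_V$ induces an endomorphism $\varphi_V$ of $(E,\theta)|_V$.

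On a dense Zariski open subset of $X$, the sheaf $E$ is locally free and splits along the sheets of $X_b$. There $g_V$ acts on $E$, and the $\varphi_V-\varepsilon g_V$ glue to a holomorphic endomorphism. Its eigenvalues are locally bounded on $X$, so they are constant. Near a general point we may triangularize $\theta$ and $\varphi_V$ simultaneously, and we find
\begin{equation}\label{E:trace}
\tr(\theta^{j-1}d\varphi_V)=\varepsilon\textstyle\sum_i\xi_i^{j-1}a_i .
\end{equation}
The left side does not depend on the frame, because $\theta$ and $\varphi_V$ commute.

Let $x$ be such a point and let $\partial$ be a vector field near $x$. In a frame of $\cE$ near $(x,\zeta)$, write $\nabla_\partial=\lambda\partial+\Theta$ and $w_V=w+\Psi$. The function $\tilde h_j=\tr\Theta(x)^j/j$ lifts the value on $\partial(x)$ of the $j$-th component of $h$. The commutation of $w_V$ and $\nabla_\partial$ reads $w(\Theta)=\lambda\partial\Psi+[\Theta,\Psi]$, whence
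\[
w(\tilde h_j)=\lambda\tr(\Theta^{j-1}\partial\Psi)(x).
\]
The vector $(w(\tilde h)/\lambda)(\zeta)\in B$ does not depend on the local lift $\tilde h$, and by \eqref{E:trace} it equals $\varepsilon\Tr a$. The lemma follows from the definition of $\cP$.
\end{proof}

\begin{proposition}\label{P:abel}
There is a class $\gamma\in H_1(X_b,A;\Z)$, whose boundary is $\pm(z_1+\dots+z_n)$ modulo points over $x_0$, such that
\[
\int_\gamma a=\langle p,\Tr a\rangle\qquad\text{for all }a\in\Gamma(X_b,\cO^c/\C).
\]
\end{proposition}

\begin{proof}
By the theorem on formal functions, $H^*(Z_0^{(k)},\cG_k\otimes\cP_p)\neq0$ for some $k$. Choose a weight of $\HH$ on this space, and represent it by a class $\gamma$. The subtorus which changes the trivialization at a point $z\in A$, not over $x_0$, acts trivially on $Z_0^{(k)}$, and on $\cG_k$ with weight $\pm\#\{i:z_i=z\}$. This gives the boundary of $\gamma$.

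It remains to show that, for every algebraically $\Ga$-equivariant coherent sheaf $\cF$ on $Z_0^{(k)}$, the only eigenvalue of $c_a(t)$ on $H^*(\cF\otimes\cP_p)$ is the number given by Lemma~\ref{L:fixed}. The relation then holds for $\gamma$ or for $-\gamma$. By induction on the support of $\cF$, we may replace $Z_0^{(k)}$ by the normalization of an invariant subvariety. On a normal projective variety, $\cP_p$ is algebraic and has an algebraic $\Ga$-linearization. The given holomorphic linearization differs from it by a character of $\C$, which can be read at a fixed point. Since algebraic representations of $\Ga$ are unipotent, the claim follows.
\end{proof}

\subsection{Proof of Proposition~\ref{P:dim}}
The residues of our Higgs fields are nilpotent. So $X_b$ lies in the union of the subbundles $T^*D_I^\circ\subset\Tl|_{D_I^\circ}$, where the $D_I^\circ$ are the strata of $(X,D)$. A smooth variety $V$ mapping to this union carries a regular one-form $\vartheta$, the pullback of the Liouville form
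\[
\textstyle\sum_i\eta_i\,dx_i/x_i+\sum_j\eta_j\,dx_j,
\]
in which one omits the terms where $x_i$ vanishes identically on $V$. Indeed, if $x_i=\prod u_l^{m_l}$ is a local factorization on $V$, then $\prod u_l$ divides $\eta_i$, and $\eta_i\,dx_i/x_i$ is a multiple of $\sum_lm_l(\prod_{l'\neq l}u_{l'})du_l$. This expression pulls back to zero on any smooth variety mapping to $\{x_i=0\}$. Therefore $\vartheta$ is compatible with pullbacks.

Let $Y$ be a smooth connected open subset of $\Sigma$, and let $R$ be the Zariski closure of its image in $(\Tl)^n\times B$. Over $R$ we have the reduced family $\cX$ of the varieties $X_b$, and the family $\cA\subset\cX$ of the sets $A$. Let $\cX_0$ be the disjoint union of resolutions of $\cX$ and of $\cA$, and let $\cX_1$ be a resolution of $(\cX_0\times_\cX\cX_0)_{\mathrm{red}}$. After shrinking $R$ and $Y$, we may assume the following.
\begin{itemize}
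\item The variety $R$ is smooth, $\cA$ is finite \'etale over $R$, the varieties $\cX_0$ and $\cX_1$ are smooth and projective over $R$, and $(\cX,\cA)$ is topologically locally trivial over $R$.
\item The map $\cX\to X\times R$ is \'etale over the general point of each fibre of $X\times R\to R$.
\item Each $\pi(z_i)$ stays in one stratum $D^\circ_{I_i}$.
\end{itemize}

The form $d\vartheta$ vanishes on the fibres of $\cX_0\to R$, which are projective. Contracting it with a lift of a tangent vector $v$ to $R$ thus gives a well defined holomorphic one-form $a_v$ on the fibre, and $a_v$ is closed. Its two pullbacks to the fibre of $\cX_1$ coincide. In particular $a_v$ vanishes on the smooth locus of the inverse image $F$ of any point $z\in X_b$, so it has a unique primitive near $F$ which vanishes on $F$. The two pullbacks of this primitive to $\cX_1$ differ by a locally constant function which vanishes over $z$. They therefore agree over a neighbourhood of $z$, and the primitive descends to a section of $\cO^c$. Hence $a_v\in\Gamma(X_b,\cO^c/\C)$. On a sheet $\xi_i$ the form $a_v$ is the derivative of $\xi_i$ along $v$, so that
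\[
\Tr a_v=db(v).
\]

Let $\gamma$ be a flat family of classes, over a small open subset of $R$, with boundary as in Proposition~\ref{P:abel}. Let $\beta_\gamma$ be the one-form $v\mapsto\int_\gamma a_v$. Lift a semialgebraic representative of $\gamma$, piece by piece, to a chain $\hat\gamma$ in one fibre of $\cX_0$. Its boundary is the sum of $\partial\gamma$, placed in the component $\cA$ of $\cX_0$, and of differences between the two projections of points of $\cX_1$. Move these points along local holomorphic sections of $\cX_1\to R$, and move $\hat\gamma$ with them. In the formula for the derivative of $\int_{\hat\gamma}\vartheta$, their contributions cancel. The points over $x_0$ contribute nothing, as $\vartheta$ vanishes on $T^*_{x_0}X$. Thus
\[
d\int_{\hat\gamma}\vartheta=\beta_\gamma\pm\sum_iz_i^*\vartheta .
\]

By Proposition~\ref{P:abel}, each point of $Y$ satisfies $\beta_\gamma=\langle p,db\rangle$ for one of countably many $\gamma$. By Baire's theorem one $\gamma$ works on an open subset of $Y$. There the form $\langle p,db\rangle\pm\sum z_i^*\vartheta$ is exact. This open set is therefore isotropic for a symplectic form on $\prod_iT^*D^\circ_{I_i}\times T^*B$, and its dimension is at most $nd+e$.\qed

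\subsection{End of the proof of Theorem~\ref{T:hol}}

\begin{lemma}\label{L:hilb}
Let $\cF$ be a coherent analytic sheaf near $\PP^l\times\{0\}$ in $\PP^l\times\C^k$, with support of dimension at most $\delta$. Let $O=\C\{u_1,\dots,u_k\}$, and let $c_1,\dots,c_k$ be positive integers. Then the cohomology of
\[
R\Gamma(\PP^l\times\{0\},\cF(q))\otimes^L_OO/(u_1^{c_1q},\dots,u_k^{c_kq})
\]
has dimension $O(q^\delta)$ as $q\to\infty$.
\end{lemma}

\begin{proof}
For large $q$ the first factor is the part of degree $q$ of a finitely generated graded $O[x_0,\dots,x_l]$-module of dimension at most $\delta+1$. The ideal is monomial. So the dimensions of the Tor groups can only increase when we replace this module by its $(u)$-adic graded module, and then by an initial module for a monomial order. The dimension of the module does not increase. A monomial module is an iterated extension of rings $\C[u_J,x_{J'}]$ of coordinate subspaces, here with $|J|+|J'|\leq\delta+1$. For these the bound is clear from the Koszul complex.
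\end{proof}

The \'etale coordinates on $U^n$ make $M=H^i(U^n\times Z_s,\cV)$ a module over the Weyl algebra in $nd$ variables. Let $\Delta$ be a very ample effective divisor on $X^n$ whose support is the complement of $U^n$. Indicate weight spaces by a subscript, and put
\[
F_qM=\text{image of }H^i(X^n\times Z,\cV(q\Delta))_q\text{ in }M.
\]
Since $Z$ is $Z_s\times\Gm$ over $\lambda\neq0$, this increasing filtration is exhaustive. After replacing $\Delta$ by a multiple, the generators of the Weyl algebra send $F_qM$ into $F_{q+1}M$.

Let $b_1,\dots,b_e$ be homogeneous coordinates on $B$, with dual coordinates $p_1,\dots,p_e$. For a local lift $\tilde h$, set $v_a=(b_a-\tilde h_a)/\lambda\in\cO_Z[\lambda^{-1}][b]$. The monomials of degree less than $q$ in each $v_a$ span an equivariant locally free $\cO_Z$-module $\cP^{(q)}$, which does not depend on $\tilde h$. It has a filtration whose graded pieces are copies of $\cO_Z$ with generators of nonnegative weights. Let $p_a$ act by $\partial/\partial v_a$. Then $\cP^{(q)}$ is locally free of rank one over $\cO_Z[p]/(p_1^q,\dots,p_e^q)$, with generator $\prod v_a^{q-1}$. Replacing $\tilde h$ by $\tilde h+\lambda u$ multiplies this generator by $\exp(-\langle p,u\rangle)$. Hence
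\[
\cP^{(q)}|_{Z_0^\an}\simeq\cP/(p_1^q,\dots,p_e^q).
\]

The $q^e$ monomials of degree less than $q$ in each $b_a$ are global sections of $\cP^{(q)}$. Multiplying by them and by powers of $\lambda$, we get for some constant $c$
\begin{align*}
q^e\dim F_qM&\leq\dim H^i(X^n\times Z,\cV(q\Delta)\otimes\cP^{(q)})_{cq}\\
&\leq\sum_{w\leq cq}\dim H^i(X^n\times Z_0,\cV_0(q\Delta)\otimes\cP^{(q)})_w .
\end{align*}
The second inequality uses flatness over $\mathbb A^1$ and Lemma~\ref{L:weights}. In the last sum the weights are bounded below independently of $q$, because $Rh_*\cV_0$ is an equivariant coherent complex on $X^n\times B$. So, for a suitable constant $c'$, the sum is unchanged if we tensor with the Koszul complex of $b_1^{c'q},\dots,b_e^{c'q}$. The resulting complex has proper support. By GAGA its cohomology is that of
\[
\cN(q\Delta)\otimes^L\cO/(b_1^{c'q},\dots,b_e^{c'q},p_1^q,\dots,p_e^q).
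\]
The support $\Sigma$ is finite over $X^n\times B\times B^*$. By Proposition~\ref{P:dim} and Lemma~\ref{L:hilb}, this cohomology has dimension $O(q^{nd+e})$.

Thus $\dim F_qM=O(q^{nd})$. By Bernstein's criterion $M$ is holonomic over the Weyl algebra. As a $\cD_{U^n}$-module it is a quotient of the inverse image of this holonomic module, so it is holonomic.\qed

\section{Periodic holonomic modules}\label{S:mellin}

We prove Theorem~\ref{T:mellin} by induction on $\mu$, the case $\mu=0$ being trivial. We write $\chi^\sigma$ for $\chi_{\exp2\pi i\sigma}$. The claim is that $(\Sol M_\sigma)$ is dominated by $(\chi^\sigma)$, for almost all $\sigma$.

\subsection{Reduction to the generic point}
The characteristic variety of $M$ is invariant under $\Z^\mu$, so it is defined over $k^{\Z^\mu}=k_0$. The support of a constituent $\IC(L')$ of $\Sol M_\sigma$ is therefore one of finitely many subvarieties $Y'$, independent of $\sigma$. Fix one of them, of dimension $l$. It is enough to dominate the local systems $L'$ on a dense smooth affine open subset of $Y'$, since extension by zero from such a set is exact on perverse sheaves.

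Embed $Y$ in $\mathbb A^n$ and extend $M$ to $(\PP^1)^n$ by direct image. Choose a coordinate projection $\varpi:(\PP^1)^n\to(\PP^1)^l$ which is generically finite on $Y'$. Apply the functor \eqref{E:exact} to each of the other $n-l$ factors, with points $u,u'$ defined over $k_0$. The complex $\cB$ is the solution complex of a regular holonomic module over $k_0$, and $\Sol$ commutes with non-characteristic tensor products and proper direct images. The result is thus $\Sol M'_\sigma$, up to a shift, for a periodic holonomic module $M'$ on $(\PP^1)^l$. By exactness, $\varpi_*L'$ is generically a subquotient of the local system $\Sol M'_\sigma$. So $L'$ is generically a subquotient of $\varpi^{-1}\Sol M'_\sigma$.

We may therefore assume that $M$ is a vector bundle with connection on a connected affine variety $Y$. It suffices to find its constituents at the generic point.

\subsection{Holonomic lattices}\label{ss:lattice}
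Let $\mathbf A$ be the ring of differential operators on $Y\times\Gm^\mu$ over $k_0$. Identify $\sigma_i$ with $t_i\partial_{t_i}$, and the $i$-th translation with $t_i^{-1}$. Then $M$ is a module over the Ore localization $\mathbf A_k=k\otimes_{k_0[\sigma]}\mathbf A=\cD(Y_k)\rtimes\Z^\mu$. The following is the argument of Loeser and Sabbah \cite{LS}.

Choose a finitely generated $\mathbf A$-submodule $M_0$ with $kM_0=M$, and put $\delta=\dim Y+\mu$. The $\mathbf A$-module $M_1=\Ext^\delta(\Ext^\delta(M_0,\mathbf A),\mathbf A)$ is holonomic. The complex
\[
\RHom_{\mathbf A_k}(M,\mathbf A_k)\simeq\RHom_{\cD(Y_k)}(M,\cD(Y_k))[-\mu]
\]
is concentrated in degree $\delta$, so biduality gives $k\otimes_{k_0[\sigma]}M_1\simeq M$.

Write $\sigma=(s,\sigma')$ and $k'=k_0(\sigma')$. Then $M^\flat=k'\otimes_{k_0[\sigma']}M_1$ is a periodic $\cD$-module on $(Y\times\Gm)_{k'}$, with $\mu-1$ parameters. It is holonomic, being a direct image of the twist of $M_1$ by a Kummer connection. We recover $M$ from $M^\flat$ by inverting the nonzero polynomials in $s$.

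\subsection{End of the proof of Theorem~\ref{T:mellin}}
We use the filtration by growth of the solutions of a recurrence, which goes back to Perron and Kreuser; compare \cite{Ram}. Let $\tau$ be the translation of $s$. By the cyclic vector lemma, over $k'(Y)(s)$ the difference module $M$ is defined by an operator
\[
\Pi=\textstyle\sum_{j=0}^\rho q_j(y,s)\tau^j,\qquad q_0q_\rho\neq0,
\]
with coefficients polynomial in $s$. Its \emph{slopes} are the numbers $a$ for which the maximum of $\deg q_j+aj$ is attained more than once. Replacing $(\tau,s)$ by $(\tau^l,s/l)$ multiplies the slopes by $l$. This replacement is harmless, because $\chi^{s/l}$ is a direct summand of the direct image of $\chi^s$ by $t\mapsto t^l$. So we may assume that the slopes are integers.

Fix $\sigma=(s_0,\sigma')$, generic over $k_0$. Let $\cS$ be the sheaf on $Y^\an$ of series $\sum_{n\geq0}c_n(y)t^{s_0+n}$ with holomorphic coefficients, modulo finite sums. Here $s=t\partial_t$ and $\tau=t^{-1}$. Let $\cS_a$, respectively $\cS_{(a)}$, be the subsheaf defined by the locally uniform estimate $c_n=O(R^nn!^a)$ for some, respectively for every, $R>0$. A polynomial in $s$ whose leading coefficient is an invertible function acts invertibly on these sheaves. For each of them, or a quotient of two of them, say $\cF$, put
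\[
\Sol(M,\cF)=\RHom_{\cD(Y_k)\rtimes\tau^\Z}(M,\cF).
\]
This complex is obtained by solving first the difference equation and then the differential equations. A germ of solution of the difference equation in $\cS$ extends uniquely to all $n$, so $\Sol(M,\cS)=\Sol M_\sigma$. On a dense Zariski open subset of $Y$, where all the relevant leading coefficients are invertible, the first step is the complex $\Pi:\cF\to\cF$. We work on this open set.

Let $a_-<a_+$ be consecutive elements of the set formed by the slopes and $\pm\infty$, and put $\cS_{-\infty}=0$ and $\cS_{(+\infty)}=\cS$. We claim that $\Pi$ is bijective on $\cS_{(a_+)}/\cS_{a_-}$. Let $j$ realize the maximum for $a_-<a<a_+$. Locally on $Y$, fix a large constant $R$, and call a sequence $w_n>0$ \emph{admissible} if
\[
Rn^{a_-}\leq w_{n+1}/w_n\leq R^{-1}n^{a_+}\qquad\text{for large }n.
\]
Consider sequences indexed by $n\geq n_0$, with $n_0$ large. As an operator from those which are $O(w_n)$ to those which are $O(w_{n+j})$, the operator $q_j^{-1}\Pi$ is a small perturbation of $\tau^j$. It is therefore onto, and its kernel is parametrized by the first $j$ terms. The maximum of two admissible sequences is admissible, so the germs of solutions which are $O(w_n)$ do not depend on $w$. Each of $\cS_{(a_+)}$ and, if $a_-$ is finite, $\cS_{a_-}$ is a union of spaces $O(w_n)$ with $w$ admissible. So $\Pi$ is onto on both, with the same kernel. If $a_-=-\infty$, then $j=0$ and the kernel is zero. This proves the claim.

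Thus $\Sol M_\sigma$ is generically an iterated extension of the complexes $\Sol(M,\cS_a/\cS_{(a)})$, where $a$ runs over the slopes. Division of $c_n$ by $\Gamma(s_0+n)^a$ identifies this complex with $\Sol(M^{(a)},\cS_0/\cS_{(0)})$, where $M^{(a)}$ is the periodic module obtained by replacing $\tau$ with $s^{-a}\tau$. Apart from the factor $t^{s_0}$, the sheaf $\cS_0/\cS_{(0)}$ is the quotient of the holomorphic functions on small punctured discs by those on $\C^*$. With the notation of Section~\ref{ss:lattice}, put $G=\Sol\bigl((M^{(a)})^\flat_{\sigma'}\bigr)\otimes\chi^{-s_0}$. Our complex is then the cone of
\[
R\pr_{Y*}G\longrightarrow(Rj_*G)|_{t=0},\qquad j:Y\times\Gm\hookrightarrow Y\times\PP^1 .
\]
When $\exp2\pi is_0$ avoids a finite set, depending on $\sigma'$, the monodromy of the nearby cycles of $G$ at $0$ and $\infty$ does not have the eigenvalue $1$. Then $j_!G=Rj_*G$, and the cone is $R\pr_{Y!}G[1]$. By the induction hypothesis and Lemma~\ref{L:dom}, these complexes are dominated by $(\chi^\sigma)$ for almost all $\sigma$.\qed

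\section{Reconstruction from curves}\label{S:main}

A \emph{kernel} is a system $\kappa=(Y,f,g,W)$, where $Y$ is smooth and connected, $f:Y\to U$ and $g:Y\to C^N\times\Gm^m$ are morphisms, and $W$ is an irreducible local system on $Y$. In this section, $(L,\omega)$ always denotes a marked irreducible local system of rank $r$ on $U$. We say that $\kappa$ \emph{covers} $(L,\omega)$ if $L$ occurs in $Rf_*(W\otimes g^{-1}F_{L,\omega})$. We first show that finitely many kernels cover all $(L,\omega)$, and then make them Hodge.

\subsection{The inversion formula}
Call $s\in\C^m$ \emph{non-resonant} if no difference $s_{ij}-s_{ij'}$ is a nonzero integer.

\begin{lemma}\label{L:free}
A torsion-free logarithmic connection $E$ with non-resonant exponents is locally free.
\end{lemma}

\begin{proof}
Take local coordinates $x_1,\dots,x_d$ adapted to $D$. Decomposing under the commuting operators $\nabla_{x_a\partial_a}$, we write the completed stalk of $E$ as the completion of a finitely generated $\C^d$-graded $\C[x]$-module $E'$. Since $x_a$ is injective on $E'$, we have
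\[
\Tor_q^{\C[x]}(E',\C)=\Tor_q^{\C[x]/x_a}(E'/x_aE',\C).
\]
So the $a$-th coordinate of any degree of this space is one of the exponents along $x_a=0$, or is $0$ if this hyperplane is not in $D$. But a degree of $\Tor_1$ exceeds a degree of $\Tor_0$ by a nonzero element of $\mathbb N^d$. Hence $\Tor_1=0$.
\end{proof}

Let $K_s$ be the derived restriction of $K_s^{N+1}$ to $U\times C^N$. It has holonomic cohomology by Theorem~\ref{T:hol}. The use of symmetric powers below is modelled on Deligne's vanishing theorem in the appendix of \cite{Dri}.

\begin{proposition}\label{P:inv}
Let $s$ be non-resonant, and let $E_L$ be a locally free logarithmic connection with exponents $s$, Hilbert polynomial $Q$ and irreducible local system $L$. Then $L$ occurs in $R\pr_{U*}(\DR(K_s)\otimes(L^\vee|_C)^{\boxtimes N})$.
\end{proposition}

\begin{proof}
The connection $E_L$ is stable. Its framings form a closed subset $F\simeq\PP^{r-1}$ of $Z_s$, which consists of all the points with local system $L$. Let $G$ be the relative algebraic de Rham cohomology of $E_L^\vee\otimes\cE$ along $C$. By non-resonance it is computed by the logarithmic complex on the closure of $C$, so it is a perfect complex on $Z_s$. Its fibres have cohomology in degrees $0$ and $1$. Since $L|_C$ is irreducible of rank $r$ and $\pi_1(C)\to\pi_1(U)$ is onto, they have cohomology in degree $0$ exactly along $F$.

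Away from $F$, the complex $G[1]$ is thus a vector bundle of rank $r^2(b_1(C)-1)<N$. Hence the derived symmetric power $\Sym^NG$ vanishes away from $F$, while its fibres along $F$ do not vanish. By the K\"unneth formula,
\[
J=R\pr_{U*}(\cE\otimes\Sym^NG)
\]
is a direct summand of the $\cD$-module direct image $\pr_{U+}(K_s\otimes(E_L^\vee)^{\boxtimes N})$.

We check that $J\neq0$. Over the completion of the coarse moduli space at the stable point $E_L$ there is a universal connection $\cE'$. There $Z_s$ is the bundle of lines in the dual of $\cE'|_{x_0}$, and $\cE=\cE'\otimes\cO(-1)$. So $J$ is the tensor product of a nonzero complex supported at the closed point with the direct image of $\cO(-N-1)$. The latter is a nonzero shifted vector bundle, because $N+1\geq r$.

Define $K_{s,k}$ as $K_s$, with $Z_s$ replaced by the $k$-th infinitesimal neighbourhood of $F$. Its cohomology modules are iterated extensions of the regular connection $E_L^{\boxtimes(N+1)}$. Put $\cL=(L^\vee|_C)^{\boxtimes N}$. The comparison morphism between algebraic and analytic direct images gives a commutative square
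\[
\begin{array}{ccc}
\DR\,\pr_{U+}(K_s\otimes(E_L^\vee)^{\boxtimes N})&\longrightarrow&R\pr_{U*}(\DR(K_s)\otimes\cL)\\
\big\downarrow&&\big\downarrow\\
\DR\,\pr_{U+}(K_{s,k}\otimes(E_L^\vee)^{\boxtimes N})&\overset{\sim}{\longrightarrow}&R\pr_{U*}(\DR(K_{s,k})\otimes\cL).
\end{array}
\]
The lower arrow is an isomorphism by regularity, and all the constituents of the lower row are equal to $L[d]$. As $\Sym^NG$ is supported on $F$, each fibre of $J$ is the limit of its analogues on the neighbourhoods of $F$, and these have finite dimensional cohomology. The left arrow is therefore nonzero on perverse cohomology for large $k$. Hence $L$ occurs in the upper right corner.
\end{proof}

\subsection{Varying the exponents}

\begin{proposition}\label{P:finite}
There is a finite set of kernels which cover all $(L,\omega)$.
\end{proposition}

\begin{proof}
Marked representations of $\pi_1(U,x_0)$ in $\mathrm{GL}_r$ form an affine variety. It suffices to treat one irreducible component $\cC$ which contains irreducible representations.

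\emph{The exponents fill an affine space.} Locally free logarithmic connections, with a basis at $x_0$ and an enumeration $s$ of the eigenvalues of the residues, are parametrized by countably many smooth connected varieties. Each of these maps holomorphically to the marked representations, with $\omega=\exp(-2\pi is)$. Every marked representation comes from a point with non-resonant exponents, by Deligne's extension. Apply Baire's theorem to the points of $\cC$ which lie on no other component. We obtain one such variety $J$ which contains a non-resonant point, maps into $\cC$, and has an image with nonempty interior. Let $Q$ be the Hilbert polynomial of its members.

Let $\fS\subset\C^m$ be the Zariski closure of $s(J)$. The set $\exp(-2\pi i\fS)$ lies in the closure of $\omega(\cC)$ and contains an open subset of it. So $\fS$ and this closure have the same dimension. By the theorem of Ax \cite{Ax}, $\fS$ is a translate of $\Lambda\otimes\C$, for a saturated sublattice $\Lambda\subset\Z^m$. Choose a linear map $\Z^m\to\Z^\mu$ which is bijective on $\Lambda$. It gives coordinates $\sigma$ on $\fS$, and $\chi^\sigma$ is the pullback of $\chi_\omega$ by a fixed homomorphism $\Gm^\mu\to\Gm^m$.

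Let $k_0$ be a countable algebraically closed field over which $X$, $D$, $C$, $x_0$, the polarization and $\fS$ are defined. Let $s$ now be the generic point of $\fS$, with field $k=k_0(\sigma)$. It is non-resonant. The construction of $Z_s$ and $K_s$ makes sense over $k$ and commutes with field extensions. In particular the cohomology of $K_s$ is holonomic.

\emph{The kernel is periodic.} Let $\nu\in\Lambda$, so that $\nu_{ij}=\nu_{ij'}$ whenever $s_{ij}=s_{ij'}$. Elementary transformations along the generalized eigenspaces of the residues give an equivalence $E\mapsto E^\nu$ between families of locally free logarithmic connections with exponents $s$ and those with exponents $s+\nu$. It is characterized by being the identity over $U$.

By \cite[App.\,B]{EsV}, the Chern character of $E$ is a polynomial expression in the classes of the $D_i$ and the joint eigenvalues of the residues. Thus, for each $l$, there is a polynomial $\varphi$ with rational coefficients such that $\chi(E(l))=\varphi(s)$ and $\chi(E^\nu(l))=\varphi(s+\nu)$. Since $\varphi(s)$ is an integer and $s$ is generic, $\varphi$ is constant on $\fS$. So $E$ and $E^\nu$ have the same Hilbert polynomial. By Lemma~\ref{L:free}, this applies to every geometric point of $Z_s$ and to all its saturated subconnections. Semistability and framings are therefore preserved. We obtain isomorphisms $Z_s\simeq Z_{s+\nu}$, compatible with addition in $\Lambda$ and with the universal connections on $U$. They make the cohomology modules of $K_s$ periodic.

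\emph{Conclusion.} Consider a point of $J$ with irreducible monodromy $L$, whose exponents $s$ are generic over $k_0$ and satisfy the conclusion of Theorem~\ref{T:mellin} for these modules. By Proposition~\ref{P:inv} and duality, $L^\vee$ occurs in $R\pr_{U!}(\Sol(K_s)\otimes(L|_C)^{\boxtimes N})$. Apply Theorem~\ref{T:mellin}, then Lemma~\ref{L:dom} $N$ times, and dualize again. We find a constructible complex $P$ on $U\times C^N\times\Gm^m$, independent of the point, such that $L$ occurs in $R\pr_{U*}(P\otimes F_{L,\omega})$.

The complex $P$ is an iterated extension of shifted direct images of irreducible local systems on finitely many smooth strata. These form a finite set of kernels which cover all the points just considered. Such points are dense in $J$, so their images are Zariski dense in $\cC$. By Lemma~\ref{L:closed}, the same kernels cover every irreducible point of $\cC$.
\end{proof}

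\subsection{End of the proof of Theorem~\ref{T:main}}
For a kernel $\kappa=(Y,f,g,W)$, choose a dense Zariski open set $U^\circ\subset U$ over which $f$ is smooth and is a topological fibration, and a point $x\in U^\circ$. Put $\mathbb W=W\otimes g^{-1}F_{L,\omega}$; it is semisimple by Theorem~\ref{T:NAH}\eqref{NAH1}. We say that $\kappa$ \emph{strongly covers} $(L,\omega)$ if the restriction map
\[
H^*(Y,f^{-1}L^\vee\otimes\mathbb W)\longrightarrow H^*(f^{-1}(x),f^{-1}L^\vee\otimes\mathbb W)
\]
is nonzero. Its image is invariant under $\pi_1(U^\circ,x)$, so $L|_{U^\circ}$ then embeds in some $R^if_*\mathbb W$. We have to show that finitely many kernels with $W$ Hodge strongly cover all $(L,\omega)$.

\begin{lemma}\label{L:boundary}
For every kernel $\kappa$ there is a finite set $\partial\kappa$ of kernels of smaller dimension such that each $(L,\omega)$ covered by $\kappa$ is strongly covered by $\kappa$ or covered by a member of $\partial\kappa$.
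\end{lemma}

\begin{proof}
Choose an open embedding $j:Y\to\overline Y$ in a smooth variety, with simple normal crossing boundary, such that $f$ extends to a projective morphism $\bar f:\overline Y\to U$ and $g$ extends to a morphism to $\overline C{}^N\times(\PP^1)^m$. Stratify the boundary by smooth connected varieties $Y'$, so finely that the boundary components which meet $Y'$ contain it and have global equations $u_i$ near it. We also arrange that each coordinate of $g$ sends $Y'$ either into the open curve or to one puncture. The $u_i$ define an exact tensor functor $\psi$, of iterated nearby cycles, from local systems on $Y$ to local systems on $Y'$.

We compute $\psi(g^{-1}F_{L,\omega})$ factor by factor.
\begin{itemize}
\item If a coordinate $g_c$ sends $Y'$ into $C$, then $\psi(g_c^{-1}L^\vee)=(g_c|_{Y'})^{-1}L^\vee$.
\item Each coordinate on $\Gm^m$ is a monomial in the $u_i$ times a unit. The corresponding factor is the pullback of $\chi_\omega$ by the restrictions of these units.
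\item Suppose that $g_c$ sends $Y'$ to a puncture of $C$ on $D_i$. A local coordinate at the puncture pulls back to a monomial times a unit $\epsilon_c$. Then $\psi(g_c^{-1}L^\vee)$ is an iterated extension of the pullbacks of the $\chi_{\omega_{ij}}$ by $1/\epsilon_c$.
\end{itemize}
A factor of the last kind can be absorbed by dividing the $(i,j)$-th coordinate of the map to $\Gm^m$ by $\epsilon_c$, and replacing $g_c$ by a constant map to $C$. We get finitely many maps $g':Y'\to C^N\times\Gm^m$, independent of $(L,\omega)$. Every irreducible subquotient of $\psi\mathbb W$ is a subquotient, hence a direct summand, of one of the semisimple local systems $W'\otimes g'^{-1}F_{L,\omega}$, with $W'$ an irreducible subquotient of $\psi W$. Let $\partial\kappa$ be the set of all the $(Y',\bar f|_{Y'},g',W')$.

Normalize $\IC(\mathbb W)$ so that it extends $\mathbb W$. The cone of $\IC(\mathbb W)\to Rj_*\mathbb W$ is an iterated extension of shifted derived direct images of local systems on the $Y'$. These are subquotients of sums of copies of $\psi\mathbb W$, by the description of the intersection complex along a normal crossing divisor \cite{CKS}. If no member of $\partial\kappa$ covers $(L,\omega)$, then $L$ does not occur in the direct image of this cone. So it occurs in the image of $R^i\bar f_*\IC(\mathbb W)\to R^if_*\mathbb W$ for some $i$. By Theorem~\ref{T:NAH}\eqref{NAH3}, there is a direct summand $L[-i]$ of $R\bar f_*\IC(\mathbb W)$ whose map to $Rf_*\mathbb W$ is nonzero at $x$. This map is a class in $H^i(Y,f^{-1}L^\vee\otimes\mathbb W)$ with nonzero restriction to the fibre.
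\end{proof}

For $t>0$, put $t\kappa=(Y,f,g,tW)$ and $t(L,\omega)=(tL,(\omega_{ij}|\omega_{ij}|^{t-1}))$. By Theorem~\ref{T:NAH}\eqref{NAH1} we have $F_{t(L,\omega)}=tF_{L,\omega}$. Proposition~\ref{P:betti} therefore gives
\begin{equation}\label{E:equiv}
\kappa\text{ strongly covers }(L,\omega)\iff t\kappa\text{ strongly covers }t(L,\omega).
\end{equation}

We now prove the following statement: \emph{if a set $\cL$ of pairs $(L,\omega)$ is stable under $\R_{>0}$ and is covered by a finite set $\cK$ of kernels, then it is strongly covered by finitely many Hodge kernels.} Together with Proposition~\ref{P:finite}, this gives Theorem~\ref{T:main}. Call $(\dim Y,\operatorname{rk}W)$ the \emph{type} of a kernel. We argue by induction on the largest type in $\cK$, for the lexicographic order. There is nothing to prove if $\cK$ is empty.

Add to $\cK$ the sets $\partial\kappa$, $\partial\partial\kappa$, and so on. This does not change the largest type, and by Lemma~\ref{L:boundary} the set $\cK$ now strongly covers $\cL$. Since $\cL$ is stable, \eqref{E:equiv} shows that $t\cK$ covers $\cL$ for every $t$. By Theorem~\ref{T:NAH}\eqref{NAH2}, there is a sequence $t\to0$ along which all the local systems $tW$ converge. Let $\cK_0$ be the set of kernels formed with the irreducible subquotients of the limits. By Lemma~\ref{L:closed}, $\cK_0$ covers $\cL$. A limit which is irreducible is Hodge. So every member of $\cK_0$ which is not Hodge has type smaller than the largest type of $\cK$.

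Let $\cL'\subset\cL$ be the set of pairs which no Hodge member of $\cK_0$ strongly covers. It is stable under $\R_{>0}$, by \eqref{E:equiv} and because Hodge kernels are fixed. By Lemma~\ref{L:boundary}, it is covered by the other members of $\cK_0$ together with the sets $\partial\kappa$ of the Hodge members. All these kernels have smaller type, so the induction hypothesis applies to $\cL'$.\qed

\subsection{Proof of Corollary~\ref{C:perv}}
A simple perverse sheaf which is not supported at a point is of the form $\IC(L)$, with $L$ irreducible on a locally closed subvariety $U\subset V$ as in our convention. Compose the map $f_a$ of Theorem~\ref{T:main} with the inclusion of $U$. This inclusion is affine, so its direct image is exact on perverse sheaves, and we obtain (1).

For (2), the relative solution complex of $\cM$ is $S$-$\C$-constructible and its formation commutes with $Li_s^*$ \cite{MFS}. The complexes $\Sol(Li_s^*\cM)$ are therefore constructible for one Whitney stratification of $V$, which is algebraic. By coherence, their stalks have bounded dimension for $s\in S'$. Their normal Morse groups then also have bounded dimension, and this bounds the ranks of their constituents. It remains to apply Theorem~\ref{T:main} to finitely many strata and finitely many ranks.\qed

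\begin{thebibliography}{99}

\bibitem{Ari01} D.~Arinkin, \emph{Orthogonality of natural sheaves on moduli stacks of $\mathrm{SL}(2)$-bundles with connections on $\PP^1$ minus $4$ points}, Selecta Math. \textbf{7} (2001), 213--239.

\bibitem{Ari11} D.~Arinkin, \emph{Cohomology of line bundles on compactified Jacobians}, Math. Res. Lett. \textbf{18} (2011), 1215--1226.

\bibitem{AF} D.~Arinkin and R.~Fedorov, \emph{An example of the Langlands correspondence for irregular rank two connections on $\PP^1$}, Adv. Math. \textbf{230} (2012), 1078--1123.

\bibitem{Ax} J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. \textbf{93} (1971), 252--268.

\bibitem{BBT} B.~Bakker, Y.~Brunebarbe and J.~Tsimerman, \emph{The linear Shafarevich conjecture for quasiprojective varieties and algebraicity of Shafarevich morphisms}, arXiv:2408.16441.

\bibitem{Bei} A.~Beilinson, \emph{On the derived category of perverse sheaves}, Lecture Notes in Math., vol. 1289, Springer, 1987, 27--41.

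\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{CKS} E.~Cattani, A.~Kaplan and W.~Schmid, \emph{$L^2$ and intersection cohomologies for a polarizable variation of Hodge structure}, Invent. Math. \textbf{87} (1987), 217--252.

\bibitem{CS} K.~Corlette and C.~Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. \textbf{144} (2008), 1271--1331.

\bibitem{DY} Y.~Deng and K.~Yamanoi, \emph{Reductive Shafarevich conjecture}, with an appendix joint with L.~Katzarkov, arXiv:2306.03070.

\bibitem{Dri} V.~Drinfeld, \emph{Two-dimensional $\ell$-adic representations of the fundamental group of a curve over a finite field and automorphic forms on $\mathrm{GL}(2)$}, Amer. J. Math. \textbf{105} (1983), 85--114.

\bibitem{EsV} H.~Esnault and E.~Viehweg, \emph{Logarithmic de Rham complexes and vanishing theorems}, Invent. Math. \textbf{86} (1986), 161--194.

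\bibitem{EtV} P.~Etingof and A.~Varchenko, \emph{Periodic and quasi-motivic pencils of flat connections}, arXiv:2401.00636.

\bibitem{FMFS1} L.~Fiorot, T.~Monteiro Fernandes and C.~Sabbah, \emph{Relative regular Riemann--Hilbert correspondence}, Proc. London Math. Soc. \textbf{122} (2021), 434--457; erratum, ibid. \textbf{123} (2021), 649--654.

\bibitem{FMFS2} L.~Fiorot, T.~Monteiro Fernandes and C.~Sabbah, \emph{Relative regular Riemann--Hilbert correspondence II}, Compos. Math. \textbf{159} (2023), 1413--1465.

\bibitem{HTT} R.~Hotta, K.~Takeuchi and T.~Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Progr. Math., vol. 236, Birkh\"auser, 2008.

\bibitem{King} A.~King, \emph{Moduli of representations of finite dimensional algebras}, Quart. J. Math. \textbf{45} (1994), 515--530.

\bibitem{Kon} M.~Kontsevich, \emph{Notes on motives in finite characteristic}, Progr. Math., vol. 270, Birkh\"auser, 2009, 213--247.

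\bibitem{Lan} A.~Langer, \emph{Semistable modules over Lie algebroids in positive characteristic}, Doc. Math. \textbf{19} (2014), 509--540.

\bibitem{Lau} G.~Laumon, \emph{Transformation de Fourier g\'en\'eralis\'ee}, arXiv:alg-geom/9603004.

\bibitem{LS} F.~Loeser and C.~Sabbah, \emph{\'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes}, Comment. Math. Helv. \textbf{66} (1991), 458--503.

\bibitem{Moc06} T.~Mochizuki, \emph{Kobayashi--Hitchin correspondence for tame harmonic bundles and an application}, Ast\'erisque, vol. 309, 2006.

\bibitem{Moc07} T.~Mochizuki, \emph{Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules}, Mem. Amer. Math. Soc. \textbf{185} (2007), nos. 869--870.

\bibitem{Moc15} T.~Mochizuki, \emph{Mixed twistor $D$-modules}, Lecture Notes in Math., vol. 2125, Springer, 2015.

\bibitem{MFS} T.~Monteiro Fernandes and C.~Sabbah, \emph{On the de Rham complex of mixed twistor $\cD$-modules}, Int. Math. Res. Not. (2013), 4961--4984.

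\bibitem{Mum} D.~Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. \textbf{9} (1969), 195--204.

\bibitem{Ram} J.-P.~Ramis, \emph{Th\'eor\`emes d'indices Gevrey pour les \'equations diff\'erentielles ordinaires}, Mem. Amer. Math. Soc. \textbf{48} (1984), no. 296.

\bibitem{Rot} M.~Rothstein, \emph{Sheaves with connection on abelian varieties}, Duke Math. J. \textbf{84} (1996), 565--598.

\bibitem{Sim90} C.~Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. \textbf{3} (1990), 713--770.

\bibitem{Sim92} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992), 5--95.

\bibitem{Sim93} C.~Simpson, \emph{Some families of local systems over smooth projective varieties}, Ann. of Math. \textbf{138} (1993), 337--425.

\bibitem{Sim94} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I, II}, Publ. Math. IH\'ES \textbf{79} (1994), 47--129, and \textbf{80} (1994), 5--79.

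\bibitem{Sim04} C.~Simpson, \emph{The construction problem in K\"ahler geometry}, Different faces of geometry, Kluwer/Plenum, 2004, 365--402.

\bibitem{Tel} C.~Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. \textbf{152} (2000), 1--43.

\end{thebibliography}

\end{document}
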